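\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fC}{\mathfrak C}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\err}{\mathrm{err}}

\begin{document}

\title[The scales of finite time bubble trees]{The scales of finite time bubble trees for two co-rotational wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which length scales $\ell_1\ll\dots\ll\ell_n\ll t$ in a Hardy field occur in finite time blow-up of finite energy $k=2$ co-rotational wave maps into $\mathbb S^2$. The answer consists of one integral condition on the outermost scale and two conditions on each pair of neighbouring scales. For every $n$, the outer scale $t|\log t|^{-\beta}$ occurs precisely when $\beta>\frac14$. The towers of exponentials found by Krieger and Palacios are the fastest possible inner rates, but far from the only ones: the inner scales may be powers of $t$, or even logarithmic corrections of $t$.
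\end{abstract}

\maketitle

\section{Introduction}

We study wave maps from $\R^{2+1}$ into $\mathbb S^2$ of co-rotation index $k=2$. The polar angle solves
\begin{equation}\label{eq:wm}
-u_{tt}+u_{rr}+\frac1ru_r=\frac{f(u)}{r^2},\qquad f(u)=2\sin(2u),
\end{equation}
and the bubble is $Q(r)=2\arctan(r^2)$. A finite energy solution on $(0,t_0]\times[0,\infty)$ is a \emph{bubble tree} with signs $\iota_j=\pm1$ and continuous length scales $\ell_1\ll\dots\ll\ell_n\ll t$ if, for some $m\in\mathbb Z$,
\begin{equation}\label{eq:tree}
u=m\pi+\sum_{j=1}^n\iota_jQ\Big(\frac r{\ell_j(t)}\Big)+\epsilon,\qquad
\lim_{t\to0}\int_0^t\Big(u_t^2+\epsilon_r^2+\frac{\epsilon^2}{r^2}\Big)r\,dr=0 .
\end{equation}
The scales only matter up to factors $1+o(1)$. By the soliton resolution theorem \cite{JL}, every finite energy solution which blows up at $t=0$ is a bubble tree.

Krieger and Palacios \cite{KP}, who write $\lambda_j=\ell_j^{-1}$, constructed for each $n$ and each $\beta>\frac32$ a tree with $\ell_n=t|\log t|^{-\beta}$ in which $\log(1/\ell_j)$ is comparable to $\int_t^{t_0}\ell_{j+1}^{-1}$. Our aim is to find \emph{all} scales which occur, among those that do not oscillate.

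Recall that a Hardy field is a field of germs, here at $t=0+$, which is closed under differentiation. Its elements are eventually monotone. The functions built from $t$ and constants by algebraic operations, $\exp$ and $\log$ form a Hardy field, and one may always adjoin primitives and exponentials \cite{Ro}.

\begin{thm}\label{thm:main}
Let $n\ge1$, and let $\ell_1\ll\dots\ll\ell_n\ll t$ be smooth positive functions which lie, together with $t$, in a Hardy field. A bubble tree with these scales and with signs $\iota_j$ exists if and only if the signs alternate and
\begin{gather}
\int_0\Big[\Big(\frac{\ell_n}t\Big)^4+\Big(\frac{t\ell_n'}{\ell_n}-1\Big)^2\Big]\frac{dt}t<\infty,\tag{A}\label{A}\\
\int_0\frac{\ell_j}{\ell_{j+1}^2}\,dt<\infty,\qquad 1\le j<n,\tag{B}\label{B}\\
\lim_{t\to0}\ \ell_{j+1}\frac{\ell_j'}{\ell_j}\le\frac4{\sqrt\pi},\qquad 1\le j<n.\tag{C}\label{C}
\end{gather}
\end{thm}

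\begin{rem}
Let $\ell_n=t|\log t|^{-\beta_n}$. Then \eqref{A} means $\beta_n>\frac14$. Given this, the following inner scales ($j<n$) occur.
\begin{itemize}
\item $\ell_j=\exp\big(-c_j\int_t^{t_0}\ell_{j+1}^{-1}\big)$, exactly when $0<c_j\le4/\sqrt\pi$ for all $j$. The theorem of \cite{KP} is stated with constants tending to $1$, while the modulation equation used there gives $4/\sqrt\pi$. Both values are covered.
\item $\ell_j=t^{a_j}$, exactly when $a_{n-1}>1$ and $a_j>2a_{j+1}-1$ for $j\le n-2$.
\item $\ell_j=t|\log t|^{-\beta_j}$, exactly when $\beta_j>2\beta_{j+1}+1$ for all $j<n$.
\end{itemize}
The outer scale $t\exp(-|\log t|^\alpha)$ occurs exactly when $0<\alpha<\frac12$.
\end{rem}

Neither half of the proof uses Hardy fields. Put $\kappa=16/\pi$ and $\ell_{n+1}=t$.

\begin{thm}\label{thm:exist}
Let $\ell_1\ll\dots\ll\ell_n\ll t$ be smooth and satisfy \eqref{A}. For $j<n$ put $\sigma_j=t\ell_j/\ell_{j+1}^2$, and assume
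\[
\sum_i\sup_{2^{-i-1}\le t\le2^{-i}}\sigma_j<\infty,\qquad
|\ell_j^{(m)}|\lesssim_m\frac{\ell_j}{\ell_{j+1}^m},\qquad
\limsup_{t\to0}\ \ell_{j+1}^2\frac{\ell_j''}{\ell_j}\le\kappa .
\]
Then there is a bubble tree with these scales and alternating signs. It also satisfies $\|\nabla_{t,r}\epsilon\|_{L^2_{r\,dr}(r\le t)}\to0$.
\end{thm}

\begin{thm}\label{thm:nec}
In every bubble tree the signs alternate, \eqref{B} holds, and
\begin{equation}\label{eq:necC}
\log\frac1{\ell_j(t)}\le\Big(\frac4{\sqrt\pi}+o(1)\Big)\int_t^{t_0}\frac{ds}{\ell_{j+1}(s)},\qquad j<n .
\end{equation}
Moreover there is $g\in L^2(dt/t)$ such that
\begin{equation}\label{eq:necA}
\int_0\frac{\ell_n^4}{t^5}\,dt<\infty,\qquad
\log\frac t{\ell_n(t)}\le C+\int_t^{t_0}g(s)\frac{ds}s=o\big(|\log t|^{1/2}\big).
\end{equation}
\end{thm}

For oscillating scales there remains a gap between these two theorems, which we do not close.

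\subsection{Previous results}
Blow-up for $k=2$ was first obtained by Rapha\"el and Rodnianski \cite{RR}, at the scale $ct|\log t|^{-1/2}$, following the work of Rodnianski and Sterbenz \cite{RS} for $k\ge4$. The range $\beta>\frac32$ originates in the work of Krieger, Schlag and Tataru on Yang--Mills fields \cite{KST}. Jendrej and Krieger \cite{JK} carried it over to \eqref{eq:wm} and built two-bubble trees, and \cite{KP} treats every $n$. In both papers the outer scale determines the inner ones through a differential equation. In infinite time, pure two-bubbles were constructed in \cite{J}, and pure towers for $k\ge3$ in \cite{HK}.

Jendrej, Yin and Zhao \cite{JYZ} proved that for $k\ge2$ the radiation of a blow-up solution cannot be smooth. The preprint \cite{LYZ} announces polynomial one-bubble rates with regular radiation. For $k=2$ this is incompatible with \eqref{eq:necA}, and it appears to conflict with \cite{JYZ} as well.

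From \cite{JK,KP} we take the idea of inserting bubbles from the outside in, the interaction law with the constant $\kappa$, and the first corrections in Section \ref{sec:start}. Our correction terms for the momentum of a bubble are in the spirit of the virial and Morawetz corrections of \cite{J,RS}. Exchanging the roles of $t$ and $r$ is a classical device in control theory, see for instance \cite{Z}, and producing a mean force by fast oscillation is the principle of Kapitza's pendulum.

\subsection{Notation}
Let $\Box=-\partial_t^2+\partial_r^2+r^{-1}\partial_r$ and $\cR[u]=r^2\Box u-f(u)$. We have
\begin{equation}\label{eq:conj}
r^2\Box(r^{-1/2}\psi)=r^{-1/2}\big(r^2(\psi_{rr}-\psi_{tt})+\tfrac14\psi\big).
\end{equation}
For functions of a rescaled radius $y$, \emph{an integral written without a measure is taken against $dy/y$}, by default over $(0,\infty)$, and $\|\cdot\|$ is the norm of $L^2(dy/y)$. We put $\la v,w\ra=\int_0^\infty vw\,y\,dy$, $\Lambda=y\partial_y$, $\cL=\Lambda^2-f'(Q)$ and
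\[
\Phi=\Lambda Q=2\sin Q=\frac{4y^2}{1+y^4}.
\]
Then
\begin{gather*}
\Lambda\Phi=f(Q)=2\Phi\cos Q,\qquad f'(Q)=4-2\Phi^2,\qquad f''(Q)=-4\Lambda\Phi,\\
\Phi\,\cL w=\Lambda\big(\Phi^2\Lambda(w/\Phi)\big),\qquad \la\Phi,\Phi\ra=2\pi,\qquad\la\Phi^2,\Phi\ra=8 .
\end{gather*}
The cutoff $\chi$ is smooth and nonincreasing, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. The symbols $o(1)$ and $\ll$ refer to $t\to0$, and $t_0$ is decreased whenever convenient. We use the standard energy class theory \cite[Chapter 8]{SS}: local well-posedness, finite speed of propagation, finiteness of the energy flux through light cones, and continuation as long as no energy concentrates at $r=0$.

\section{Starting point: the outermost bubble}\label{sec:start}

Sections \ref{sec:start}--\ref{sec:exact} prove Theorem \ref{thm:exist}. An \emph{envelope} is a positive $\Gamma\in L^2(dt/t)$ with $\Gamma(t)/\Gamma(t')\le\max(t/t',t'/t)^{1/10}$. Envelopes tend to zero, and a function with square summable dyadic suprema is bounded by an envelope. The letter $\Gamma$ denotes an envelope, which we enlarge finitely many times.

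We first change the scales by factors $1+o(1)$. Let $b=\ell_n/t$ and $\gamma=tb'/b$. After mollifying $\log b$ in the variable $\log t$, condition \eqref{A} gives
\begin{equation}\label{eq:gamma}
b^2+|(t\partial_t)^m\gamma|\lesssim_m\Gamma,\qquad m\ge0 .
\end{equation}
Next let $\eta(t)\to0$ be a positive monotone function, mollified in $\log t$. We choose it to decay so slowly that $\eta^{-C}\sigma_j$ has summable dyadic suprema for every $C$, and that $b+(\ell_{j+1}^2\ell_j''/\ell_j-\kappa)_+=o(\eta)$. Multiplying all scales by $1-\eta$ preserves \eqref{eq:gamma} and the hypotheses, and yields
\begin{equation}\label{eq:room}
\ell_{j+1}^2\ell_j''/\ell_j\le\kappa(1-\eta),\qquad j<n .
\end{equation}
Note that $\ell_j'\to0$ for all $j\le n$.

Let $T_1=y^4/(1+y^4)$, so that $\cL T_1=y^2(\Phi+\Lambda\Phi)$. Define $T_2=O(y^4)$ by $\Phi^2\Lambda(T_2/\Phi)=-\int_0^yy^2\Phi^2$. Then $\cL T_2=-y^2\Phi$, the function $T_2$ is smooth in $y^2$, and $T_2=-\frac\pi8y^2+O(1)$ at infinity, with the same bound on $\Lambda$-derivatives of the remainder.

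\begin{lem}\label{lem:outer}
With $\ell=\ell_n$ and $y=r/\ell$, let $U_n=Q(y)+\zeta$, where $\zeta=(\ell')^2T_1(y)+\ell\ell''T_2(y)$. For $r\le t/2$,
\[
|\cR[U_n]|\lesssim\frac{r^2}{t^2}\Big(b^2\Phi(y)+b^2\Gamma\,\mathbf 1_{y\ge1}+\Gamma\frac{r^2}{t^2}\Big).
\]
\end{lem}

\begin{proof}
Since $-r^2\partial_t^2Q(y)=\ell\ell''y^2\Phi-(\ell')^2y^2(\Phi+\Lambda\Phi)=-\cL\zeta$, we have
\[
\cR[U_n]=-r^2\zeta_{tt}+O(\Phi\zeta^2+|\zeta|^3).
\]
For $y\le1$ this is $O(b^4y^6)$. For $y\ge1$,
\[
\zeta=(\ell')^2-\frac\pi8\frac{\ell''}\ell r^2+O(b^2y^{-4}+b^2\Gamma),
\]
and $t\partial_t$ preserves the bound on the remainder. By \eqref{eq:gamma}, $t^2((\ell')^2)''=O(b^2\Gamma)$ and $t^4(\ell''/\ell)''=O(\Gamma)$. Together with $|\zeta|\lesssim b^2+\Gamma r^2/t^2$ and $by=r/t$, this gives the claim.
\end{proof}

\section{Outline of the inductive construction}

An inner bubble obeys, heuristically,
\[
\ell_j''=\kappa\,\frac{\ell_j}{\ell_{j+1}^2}-(\text{radiation pressure}).
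\]
The trees of \cite{KP} have no pressure. The pressure is always nonnegative, which leads to \eqref{C}. Its time integral is limited by the energy, which leads to \eqref{B}. We shall generate exactly the pressure required by the prescribed scales, using a standing wave of frequency $\ell_j^{-1}$.

To pass to an exact solution we solve the equation \emph{outwards from the axis}, with $r$ as the evolution variable. This problem is local in time and needs no orthogonality conditions. Errors grow like $r^2$, and we only have to ensure that they carry finite energy when they reach the light cone.

\subsection{The propagator from the axis}
Let $\cD=\{0<r\le t/2,\ t+r\le t_0\}$. For $(t,r)\in\cD$ the triangle $\Delta(t,r)=\{0<r'<r,\ |t'-t|<r-r'\}$ lies in $\cD$, and $t'\sim t$ on it. Put
\[
\cK F(t,r)=\iint_{\Delta(t,r)}K\,F(t',r')\,dt'\frac{dr'}{r'},\qquad
K=\frac{P_{3/2}(Z)}{2\sqrt{rr'}},\quad Z=\frac{r^2+r'^2-(t-t')^2}{2rr'},
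\]
where $P_{3/2}$ is the Legendre function. We have $r^2(Z_r^2-Z_t^2)=Z^2-1$ and $r^2(Z_{rr}-Z_{tt})=2Z$. Hence $P_{3/2}(Z)$ is the Riemann function of $\partial_r^2-\partial_t^2-\frac{15}{4r^2}$, and \eqref{eq:conj} gives $(r^2\Box-4)\cK F=F$.

Since $1\le Z\le r/r'$, we have $|K|+r'|\nabla_{t',r'}K|\lesssim r/r'^2$. Therefore
\begin{equation}\label{eq:K1}
|\cK F(t,r)|\lesssim r^2\sup_{t'}\int_{(t',r')\in\Delta(t,r)}\frac{|F(t',r')|}{r'^2}\frac{dr'}{r'} .
\end{equation}
Suppose that $F=F_0+\partial_tF_1+\partial_rF_2$, with $|F_0|+r^{-1}(|F_1|+|F_2|)\le r^2H$ and $H\to0$ at the axis. Integration by parts gives
\begin{equation}\label{eq:K2}
|\cK F(t,r)|\lesssim r^2\sup\int H\,\frac{dr'}{r'},
\end{equation}
where the supremum is over the segments $t'=\mathrm{const}$ in $\Delta(t,r)$ and its two characteristic sides.

\subsection{Inductive hypothesis}
For $j=n,n-1,\dots,1$ we construct a smooth $U_j$ on $\cD$ with the following properties.
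\begin{enumerate}
\item[(H1)] $U_j=\sum_{i\ge j}(-1)^{i-j}Q(r/\ell_i)+\zeta$, where
\[
|\zeta|+r|\nabla\zeta|\lesssim\Gamma\cdot(r/t)^{1/2}+b^2\min(1,r/\ell_n).
\]
\item[(H2)] $|\cR[U_j]|\lesssim\Gamma r/t$ and $|\cK\cR[U_j]|\lesssim\Gamma r^2/t^2$.
\item[(H3)] For $r\le\ell_j/2$ we have $U_j=X g(t,X)$ with $X=r^2/\ell_j^2$. All $(\ell_j\partial_t)^m\partial_X^lg$ are bounded, and $g(t,0)=2+o(\eta)$.
\end{enumerate}
For $j=n$ these follow from Lemma \ref{lem:outer} and \eqref{eq:K1}, because $b^2\log(1/b)\lesssim1$.

\section{Construction of the approximate solution}

\begin{prop}\label{prop:insert}
If $U_{j+1}$ satisfies \textup{(H1)--(H3)}, then there is $U_j$ satisfying \textup{(H1)--(H3)}.
\end{prop}

The proof occupies this section. Write $\mu=\ell_j$, $\nu=\ell_{j+1}$, $\rho=\mu/\nu$, $\sigma=\sigma_j$ and $h=-U_{j+1}$. Thus $\rho=\sigma\nu/t$, and $\eta^{-C}\rho\to0$ for every $C$.

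\medskip
\noindent{\bf Step 0}: \emph{Adapted null coordinates.}
Let $S'=1/\mu$ and $T=S^{-1}$, and define $(s,y)$ by $s\pm y=S(t\pm r)$. We regard functions of time as functions of $s$ by evaluating them at $T(s)$. Primes on $\mu$ remain $t$-derivatives. Then $|\partial_s^m\mu|\lesssim\rho^m\mu$ and $|\partial_s^m\rho|\lesssim\rho^{m+1}$. Put
\[
Y=\sqrt{1+y^2},\qquad z=\rho(s)Y,\qquad\Omega=\{\rho(s)y\le c\}.
\]
The small constant $c$ will be decreased finitely many times. In $\Omega$ we have $r\sim\mu y$ and $r\le\nu/2$.

We work with functions of $(s,\theta,y)$ which are $2\pi$-periodic in $\theta$, and set $\theta=s$ at the end. The mean in $\theta$ is denoted by a bar. With $D=\partial_s+\partial_\theta$,
\begin{equation}\label{eq:box}
r^2\Box=Ny^2\Big(\partial_y^2-D^2+\frac{r_y\partial_y-r_sD}r\Big),\qquad N=\frac{r^2}{y^2T'(s+y)T'(s-y)} .
\end{equation}
In $\Omega$, the statement $w=O(X)$ will mean that
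\[
|\partial_s^m\partial_\theta^lw|\lesssim_{m,l}\eta^{-C_{m,l}}\rho^mX\qquad\text{for all }m,l,
\]
and that for $y\le1$ the function $w$ is smooth in $y^2$, with bounds of the same form for its $y^2$-derivatives. With $\beta=(\mu')^2+\mu\mu''$ and $g_0=g(T(s),0)$, Taylor's formula and (H3) give
\begin{equation}\label{eq:taylor}
\begin{gathered}
\frac r{\mu y}=1+O(z^2),\qquad \frac{yr_y}r=1+\frac\beta3y^2+O(z^4),\qquad\frac{r_s}r=O(\rho),\\
N=1+\Big((\mu')^2-\frac{2\beta}3\Big)y^2+O(z^4),\qquad h=-g_0\rho^2y^2+O(z^4).
\end{gathered}
\end{equation}
These functions do not depend on $\theta$. We define classes of errors and of corrections by
\begin{align*}
F\in\fE_q:&\quad \bar F=O(z^qY^{-2}),\quad F=O(z^qY^{-1}),\quad F\text{ vanishes to order $4$ at }y=0;\\
w\in\fC_q:&\quad w,\ \Lambda\bar w=O(z^qY^{-2}),\quad\Lambda w=O(z^qY^{-1}),\quad w|_{y=0}=0.
\end{align*}
The classes decrease as $q$ increases. All errors below vanish to order $4$ automatically, since $r^2\Box-4$ removes the term of order $r^2$.

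\medskip
\noindent{\bf Step 1}: \emph{The linearised equation.}

\begin{lem}\label{lem:solve}
Let $2\le q<4$ and $F\in\fE_q$. Assume that $\bar F$ is defined and obeys its bound for all $y>0$, and that $\int\bar F\Phi=0$. Then there is $w\in\fC_q$ with $(r^2\Box-f'(Q))w-F\in\fE_{q+1}$.
\end{lem}

\begin{proof}
We solve $(\cL-y^2\partial_\theta^2)w=F$ from $y=0$, with $s$ as a parameter. For the mean,
\[
\Phi^2\Lambda(\bar w/\Phi)=\int_0^y\bar F\Phi=-\int_y^\infty\bar F\Phi=O(\rho^qY^{q-4}),
\]
and a second integration gives the bounds on $\bar w$ and $\Lambda\bar w$.

The Fourier mode $k\ne0$ solves $(\Lambda^2-4+k^2y^2)w_k=F_k-2\Phi^2w_k$. Put $m(x)=\min(x^2,x^{-1/2})$ and $m^*(x)=\max(x^{-2},x^{-1/2})$. Variation of constants with Bessel functions of order two has a kernel bounded by $Cm(|k|y)m^*(|k|y')$ for $y'\le y$. Since $mm^*\le1$ and $\int\Phi^2<\infty$, Gronwall's lemma gives
\[
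|w_k(y)|\lesssim m(|k|y)\int_0^ym^*(|k|y')|F_k(y')|\frac{dy'}{y'} .
\]
The same holds for $\Lambda w_k$ with an extra factor $|k|Y$. As $q-1>\frac12$, these are the required bounds. Powers of $k$ are absorbed by the smoothness in $\theta$. Smoothness in $y^2$ holds because $y^{-2}w_k$ solves a radial elliptic equation in $\R^6$ with smooth coefficients and source $y^{-4}F_k$.

By \eqref{eq:box}, the remaining error is
\begin{equation}\label{eq:rem}
(N-1)\big(F+f'(Q)w\big)+N\Big[\Big(\frac{yr_y}r-1\Big)\Lambda-y^2\Big(2\partial_s\partial_\theta+\partial_s^2+\frac{r_s}rD\Big)\Big]w .
\end{equation}
It lies in $\fE_{q+1}$ by \eqref{eq:taylor}.
\end{proof}

Let $\varphi\not\equiv0$ be the real solution of $(\cL+y^2)\varphi=0$ which is regular at the origin. We normalise it so that
\[
\varphi=\varphi_\infty+O(y^{-3/2}),\qquad\varphi_\infty=2y^{-1/2}\cos(y+\vartheta)
\]
at infinity, with the same bound for the derivative of the remainder. For an amplitude $A(s)$ define
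\begin{align*}
W_\infty[A]&=r^{-1/2}\sum_\pm(\sqrt\mu A)(s\pm y)\cos(\theta\pm y\pm\vartheta),\\
W[A]&=A(s)\varphi\cos\theta+(1-\chi(y))\big(W_\infty[A]-A(s)\varphi_\infty\cos\theta\big).
\end{align*}
The function $W_\infty$ is defined on all of $\cD$, and $r^2\Box W_\infty=\frac14W_\infty$ by \eqref{eq:conj}.

\begin{lem}\label{lem:wave}
If $A=O(\rho^{q-1})$ with $q\ge2$, then $W[A]$ has mean zero, and
\begin{gather*}
W[A]=O(\rho^{q-1}Y^{-1/2}),\qquad W[A]-A\varphi\cos\theta=O(\rho^qY^{1/2}),\\
(r^2\Box-f'(Q))W[A]\in\fE_q .
\end{gather*}
Moreover $\mathfrak p:=\int\varphi^2\,\Phi\,\Lambda\Phi>0$.
\end{lem}

\begin{proof}
The first two bounds follow from the mean value theorem and \eqref{eq:taylor}. For $y\le2$ the second one also holds for $y$-derivatives, and \eqref{eq:rem} gives the third claim there. For $y\ge2$ apply \eqref{eq:rem} to $A(\varphi-\varphi_\infty)\cos\theta$, and use $(\cL+y^2)\varphi_\infty=(\frac14-f'(Q))\varphi_\infty$. This gives
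\[
(r^2\Box-f'(Q))W=\big(\tfrac14-f'(Q)\big)(W_\infty-A\varphi_\infty\cos\theta)+O(\rho^qY^{1/2})=O(\rho^qY^{1/2}).
\]
Finally, let $M=\int_0^yy^2\varphi\Phi=-\Phi^2\Lambda(\varphi/\Phi)$. Two integrations by parts give
\[
0<\|M/y\|^2=\int M\varphi\Phi=-\frac12\int\Phi^4\Lambda\big((\varphi/\Phi)^2\big)=2\mathfrak p.\qedhere
\]
\end{proof}

\noindent{\bf Step 2}: \emph{Choice of the amplitude and iteration.}
With $Q=Q(y)$, let
\begin{gather*}
\mathcal E[d]=\cR[Q+h+d]-\cR[h]=\mathcal E[0]+(r^2\Box-f'(Q))d-\mathcal N(d),\\
\mathcal N(d)=f(Q+h+d)-f(Q+h)-f'(Q)d .
\end{gather*}
From \eqref{eq:taylor} and $f(Q+h)=f(Q)\cos2h+f(h)\cos2Q$ we get $\mathcal E[0]-F_*\in\fE_4$, where
\[
F_*=y^2\Big[\Big((\mu')^2-\frac{2\beta}3\Big)\Lambda\Phi+\frac\beta3\Phi-2g_0\rho^2\Phi^2\Big],\qquad
\int F_*\Phi=2\pi\Big(\mu\mu''-\frac{\kappa g_0}2\rho^2\Big).
\]
By \eqref{eq:room} and (H3) the last expression is at most $-\pi\kappa\eta\rho^2$. We may therefore define $A_0>0$ by
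\[
\mathfrak pA_0^2=-\int F_*\Phi ,
\]
and we have $A_0=O(\rho)$ and $A_0^{-1}=O(\rho^{-1})$.

Let $d=W[A]+w$ with $A=A_0+O(\rho^2)$ and $w\in\fC_2$. Let $\delta=W[B]+\wt w$ with $B=O(\rho^{q-1})$, $\wt w\in\fC_q$ and $q\ge3$. We claim that
\begin{equation}\label{eq:nl}
\begin{aligned}
-\mathcal N(d)&\equiv2A_0^2\,\varphi^2\Lambda\Phi\cos^2\theta&&\mod\fE_3,\\
-\mathcal N(d+\delta)+\mathcal N(d)&\equiv4A_0B\,\varphi^2\Lambda\Phi\cos^2\theta&&\mod\fE_{q+1}.
\end{aligned}
\end{equation}
Indeed, $d=O(zY^{-3/2})$ and $\delta=O(z^{q-1}Y^{-3/2})$, while $\bar d=O(z^2Y^{-2})$ and $\bar\delta=O(z^qY^{-2})$. The linear terms have the $\theta$-independent coefficient $f'(Q+h)-f'(Q)=O(z^2)$, so they lie in the stated classes. Every other term carries a factor $Y^{-3}$, so only the power of $z$ matters. In $\frac12f''(Q+h)d^2$ and $f''(Q+h)d\delta$ we replace $f''(Q+h)$ by $-4\Lambda\Phi$, $d$ by $A_0\varphi\cos\theta$, and $\delta$ by $B\varphi\cos\theta$. By Lemma \ref{lem:wave}, the error in each replacement has an extra factor $z$. So have the cubic terms, and so has $\delta^2$ because $q\ge3$. This proves \eqref{eq:nl}.

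By the choice of $A_0$, Lemma \ref{lem:solve} with $q=2$ applies to
\[
-F_*-(r^2\Box-f'(Q))W[A_0]-2A_0^2\varphi^2\Lambda\Phi\cos^2\theta .
\]
It yields $d=W[A_0]+w$ with $\mathcal E[d]\in\fE_3$.

Now suppose $F=\mathcal E[d]\in\fE_q$ with $3\le q<4$. Multiply $F$ by $\chi(2\rho y/c)$, extend it by zero, and halve $c$. Put $B=-(2\mathfrak pA_0)^{-1}\int\bar F\Phi=O(\rho^{q-1})$, and apply Lemma \ref{lem:solve} to
\[
-F-(r^2\Box-f'(Q))W[B]-4A_0B\varphi^2\Lambda\Phi\cos^2\theta .
\]
By \eqref{eq:nl} we obtain $\delta$ with $\mathcal E[d+\delta]\in\fE_{q+1}$. Doing this for $q=3$ and then for $q=\frac72$, we arrive at
\[
d=W[A]+w,\qquad A=O(\rho),\qquad w\in\fC_2,\qquad\mathcal E[d]\in\fE_{9/2}.
\]

\medskip
\noindent{\bf Step 3}: \emph{Gluing, and proof of Proposition \ref{prop:insert}.}
Let $\chi_0=\chi(4\rho y/c)$ and $\chi_1=\chi(2\rho y/c)$. Set
\[
U_j=\pi+h+\chi_0\cdot(Q(y)-\pi+d)+(1-\chi_0)W_\infty[A],\qquad F=\cR[U_j]-\cR[h].
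\]
Property (H3) is immediate, since $U_j=Q(y)+O(\rho)$ for $y\le1$.

For (H1), the new part of $\zeta$ is
\[
\chi_0\big(Q(y)-Q(r/\mu(t))+d\big)+(1-\chi_0)\big(\pi-Q(r/\mu(t))+W_\infty\big).
\]
In $\Omega$ we have $r/\mu(t)=y(1+O(z^2))$, and $r\nabla$ is a bounded combination of $yD$ and $\Lambda$. Hence this function and its $r\nabla$-derivative are bounded there by $\eta^{-C}\rho y^{1/2}\sim\eta^{-C}(\sigma r/t)^{1/2}$. Outside $\Omega$ the same bound is read off from the formulas, with $\sigma$ evaluated at $t$ and $t\pm r$. Since $\eta^{-C}\sigma^{1/2}\lesssim\Gamma$, (H1) follows.

It remains to prove (H2) for $F$. We first check that $F\in\fE_{9/2}$ in $\Omega$. Only the region $z\sim1$ needs attention, and there all classes $\fE_q$ coincide, as do all $\fC_q$. There $v=Q-\pi+d-W_\infty$ satisfies the bounds of $\fC_q$, and
\[
F=\chi_0r^2\Box v+[r^2\Box,\chi_0]v+\big(\tfrac14-f'(h)\big)W_\infty+O(\rho^2).
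\]
The last three terms lie in $\fE_q$. The same formula with $1$ in place of $\chi_0$ represents $\mathcal E[d]$, and so $r^2\Box v\in\fE_q$ as well.

\smallskip
\noindent$\bullet$ \emph{The term $\chi_1F$.}
It is bounded by $\eta^{-C}\rho^2y\lesssim\Gamma r/t$. Write its oscillating part as $\partial_\theta G=DG-\partial_sG$ with $G=O(z^{9/2}Y^{-1})$. At $\theta=s$ the operator $D$ is the vector field $t_s\partial_t+r_s\partial_r$. Its coefficients are $O(\mu)$, and its divergence is $\mu'(t+r)+\mu'(t-r)=O(\rho)$. Since $\rho^4y^2\sim\sigma^2r^2/t^2$, and since $F$ and $G$ vanish to order $4$ at the axis, \eqref{eq:K2} applies with
\[
H\lesssim\eta^{-C}\sigma^2t^{-2}(r/\nu)^{1/2}\,\mathbf 1_{r\le\nu}.
\]
On each segment in \eqref{eq:K2} we have $\nu=\mathrm{const}+o(r)$. Hence $|\cK(\chi_1F)|\lesssim\Gamma r^2/t^2$.

\smallskip
\noindent$\bullet$ \emph{The term $(1-\chi_1)F$.}
Here $r\gtrsim\nu(t)$, and therefore $r\gtrsim\nu(t\pm r)$. Evaluating the parameters at $t\pm r$, we have $\mu/r\lesssim\rho\lesssim\sigma r/t$. Also
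\[
\big|F-\big(\tfrac14-f'(h)\big)W_\infty\big|\lesssim W_\infty^2,\qquad|W_\infty|\lesssim\sum_\pm\eta^{-C}\rho^{3/2}\lesssim\Gamma r/t .
\]
Each summand of $W_\infty$ equals $\partial_t\big(r^{-1/2}\mu^{3/2}A\sin(S(t\pm r)\pm\vartheta)\big)$, up to an error of size $\eta^{-C}\rho^{5/2}$. By (H1), $r|h_t|+r|\partial_t\chi_1|\lesssim1$. Thus \eqref{eq:K2} applies with
\[
r^2H\lesssim\sum_\pm\eta^{-C}\rho^{5/2}\lesssim\Gamma\cdot(r/t)^{5/2}.
\]
This proves (H2) and the proposition. \qed

\section{Construction of the exact solution}\label{sec:exact}

\noindent{\bf Step 1}: \emph{The region $r\le t/2$.}
Let $U=U_1$. We seek $u=U+e$ with
\[
e=-\cK\cR[U]+\cK\big(f(U+e)-f(U)-4e\big).
\]
Let $\Psi=\sum_jQ(r/\ell_j(t))$, and use the norm $\sup_{\cD}|e|\,\Gamma^{-1}(t/r)^2\exp(-M\Psi)$ on continuous functions. By (H2), $\cK\cR[U]$ is bounded in this norm uniformly in $M\ge1$. We have
\[
|f'(U+e)-4|=8\sin^2(U+e)\lesssim r\Psi_r+\zeta^2+e^2 .
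\]
For fixed $M$ and $e$ in a fixed ball, $\int_0^{t/2}(\zeta^2+e^2)\,dr/r=o(1)$ by (H1). On $\Delta(t,r)$ we have $\ell_j(t')/r'\ge\ell_j(t)/r-o(1)$, and hence $\Psi(t',r')\le\Psi(t,r)+o(1)$. By \eqref{eq:K1}, the Lipschitz constant of the map is at most $C/M+o(1)$. Choosing $M$ large and then $t_0$ small, we obtain a solution with $|e|\lesssim\Gamma r^2/t^2$.

By \eqref{eq:conj} and (H2), $|(\partial_r^2-\partial_t^2)(\sqrt r\,e)|\lesssim\Gamma t^{-1}r^{-1/2}$. Since $\sqrt r\,e=o(r)$ at the axis, it is given by d'Alembert's formula with zero data on $r=0$. Hence $e$ is $C^1$ for $r>0$, and $|\nabla e|\lesssim\Gamma/t$.

\medskip
\noindent{\bf Step 2}: \emph{The region $t/2\le r<t$.}
Let $u_\infty=\pi\sum_j(-1)^{j-1}$, $w=u-u_\infty$, $\psi=\sqrt r\,w$, $v=t+r$ and $\xi=t-r$. The equation becomes
\begin{equation}\label{eq:null}
4\psi_{\xi v}=-r^{-3/2}\big(f(w)-\tfrac14w\big).
\end{equation}
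In the region $0<\xi\le v/3$ the right side is Lipschitz in $\psi$ with constant $Cv^{-2}$. On the line $\xi=v/3$, Step 1 provides Cauchy data with $|w|+r|\nabla w|\lesssim\Gamma$. The solution of $\psi_{\xi v}=0$ with these data satisfies
\begin{equation}\label{eq:nearcone}
|\psi|\lesssim\Gamma(v)v^{1/2},\qquad|\psi_v|\lesssim\Gamma(v)v^{-1/2},\qquad|\psi_\xi|\lesssim\Gamma(\xi)\xi^{-1/2}.
\end{equation}
Moreover
\[
\int_{3\xi}^v\int_\xi^{v'/3}\Gamma(v')v'^{-3/2}e^{-M\xi'/v'}\,d\xi'\,dv'\lesssim\frac1M\Gamma(v)v^{1/2}e^{-M\xi/v}.
\]
So for large $M$ Duhamel's formula is a contraction for the weight $\Gamma(v)v^{1/2}e^{-M\xi/v}$. Integrating \eqref{eq:null} once, we see that the solution satisfies \eqref{eq:nearcone}. Its energy in $t/2<r<t$ is therefore $\lesssim\int_0^{2t}\Gamma(\xi)^2\,d\xi/\xi=o(1)$.

\medskip
Together with (H1) and $\ell_j'\to0$, this gives \eqref{eq:tree} and $\|\epsilon_t\|_{L^2_{r\,dr}(r\le t)}\to0$. Extend $(u,u_t)$ at a small time $t_1$ to finite energy data on $r>0$, and solve backwards. In the open cone, $u/r$ and $\nabla u$ are locally bounded up to the axis. By uniqueness the new solution agrees with $u$ there. In particular no energy concentrates at positive times, and the solution exists on $(0,t_1]$. Theorem \ref{thm:exist} is proved. \qed

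\section{Technical preparations for the converse}

From now on $u$ is an arbitrary bubble tree, and the auxiliary letters of the previous sections are released. Integral identities are understood by approximation with smooth solutions on compact time intervals.

Let $u_\infty=m\pi+\pi\sum_j\iota_j$, and define $w,\psi,v,\xi$ as for \eqref{eq:null}. By \eqref{eq:tree}, $w\to0$ uniformly on $\delta t\le r\le t$ for each $\delta>0$. Put
\[
G(v)=\psi_v|_{\xi=0},\qquad H(\xi)=\psi_\xi|_{v=t_0}.
\]
Finiteness of the energy flux gives $G\in L^2(0,t_0)$, $w|_{\xi=0}\in L^2(dv/v)$, and $H\in L^2(0,\theta t_0)$ for every $\theta<1$.

\begin{lem}\label{lem:flux}
For $\delta>0$, the function $a_\delta(t)=\big(\int_{\delta t}^{t/2}(w^2+r^2|\nabla w|^2)\frac{dr}r\big)^{1/2}$ lies in $L^2(dt/t)$.
\end{lem}

\begin{proof}
Fix $\theta<1$, and let $m(v)=\sup_{0\le\xi\le\theta v}v^{-1/2}e^{-M\xi/v}|\psi(\xi,v)|$. This is a bounded function. Integrating \eqref{eq:null} over $[0,\xi]\times[v,t_0]$ gives
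\[
m(v)\lesssim\big|w|_{\xi=0}\big|+v^{-1/2}\int_0^{\theta v}|H|\,d\xi+\frac{C_\theta}Mv^{1/2}\int_v^{t_0}m(v')v'^{-3/2}\,dv'.
\]
For large $M$, Hardy's inequalities on $[v_1,t_0]$, with $v_1\to0$, show that $m\in L^2(dv/v)$. For $\xi\le\theta v$, equation \eqref{eq:null} also gives $|\psi_v-G|\lesssim v^{-1/2}m(v)$ and $|\psi_\xi-H|\lesssim\int_v^{t_0}m(v')v'^{-3/2}dv'$. Now integrate over $v/3\le\xi\le\theta v$ against $d\xi\,dv/v$.
\end{proof}

\begin{lem}\label{lem:carl}
Let $\omega(r)>0$, and suppose that $\alpha=r\omega'/\omega$ takes values in $[-1,\frac34]$ and that $r\alpha'$ and $r(r\alpha')'$ are uniformly small enough. For $\psi\in H^1$ with compact support in $r>0$,
\[
\iint\frac{\psi^2+r^2|\nabla\psi|^2}{\omega^2}\frac{dr}r\,dt\lesssim\iint\frac{|r^2(\psi_{rr}-\psi_{tt})-\frac{15}4\psi|^2}{\omega^2}\frac{dr}r\,dt .
\]
\end{lem}

\begin{proof}
Put $a=r^2/\omega^2$ and $p=ra'/a\in[\frac12,4]$, and let $\delta$ be small. Multiply $\psi_{tt}-\psi_{rr}+\frac{15}{4r^2}\psi$ by $a\psi_r+(p-\delta)\frac a{2r}\psi$ and integrate. The result is
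\[
\iint\frac a{2r}\Big[(2p-\delta)\psi_r^2+\delta\psi_t^2+\Big(\frac{15-p(p-1)(p-2)}2+O(\delta)\Big)\frac{\psi^2}{r^2}\Big]dr\,dt,
\]
provided the derivatives of $\alpha$ are $O(\delta)$. Expanding $\int\frac{ap}r(\psi_r+\frac{p-2}{2r}\psi)^2dr\ge0$ gives
\[
\int\frac{ap}r\psi_r^2\,dr\ge\int\frac a{r^3}\Big(\frac{p(p-2)^2}4-O(\delta)\Big)\psi^2\,dr .
\]
Since $15-p(p-1)(p-2)+p(p-2)^2=(5-p)(3+p)\ge7$, the quadratic form controls the left side of the lemma. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

We now replace $w$ by $\chi(4r/t)w$ and keep the names $u$ and $w$. The functions $G,H,a_\delta$ still refer to the original solution. With $a=a_{1/4}=o(1)$,
\[
r^2\Box u=f(u)+N_0,\qquad\operatorname{supp}N_0\subset\{t/4\le r\le t/2\},\qquad\int_0^\infty|N_0|\frac{dr}r\lesssim a .
\]
Furthermore $k(t):=\|u_t\|_{L^2(r\,dr)}\to0$, and the remainder in \eqref{eq:tree} tends to zero in energy and uniformly on all of $r>0$.

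\section{The mechanism governing one scale}\label{sec:mech}

Fix $j$, and write $\mu=\ell_j$, $\nu=\ell_{j+1}$ and $y=r/\mu$. After a symmetry of the equation, $u=Q(y)+\eps$, where $\eps\to0$ locally uniformly in $y>0$. \emph{All other bubbles are included in $\eps$.} Let $Z=\Phi Q/y^2$, so that $\la\Phi,Z\ra=2\pi$. By the implicit function theorem we may change $\mu$ by a factor $1+o(1)$ so that it is $C^1$ and
\[
\la\eps,Z\ra=0 .
\]
We do this for every $j$.

Put $\rho=\mu/\nu$ and $\varsigma=-\iota_j\iota_{j+1}$ if $j<n$, and $\rho=0$ if $j=n$. Put $\rho_-=\ell_{j-1}/\mu$, with $\rho_-=0$ if $j=1$. \emph{If $j>1$ we assume $\iota_{j-1}=-\iota_j$.} Section \ref{sec:inner} will show that $\varsigma=1$, so this holds for all $j$ by induction.

Let $b=\mu'$, $x=\mu'/\mu$, $p=\mu u_t$ and $q=p+b\Phi$. With $\partial_s=\mu\partial_t$ at fixed $y$,
\begin{gather*}
\eps_s=b\Lambda\eps+q,\qquad p_s=b(1+\Lambda)p+y^{-2}(\cL\eps-N),\\
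N=f(Q+\eps)-f(Q)-f'(Q)\eps+N_0 .
\end{gather*}
We introduce the partial momentum $M=\int_0^yy^2p\Phi$, the function $M_0=\int_0^yy^2\Phi^2=2Q-\Phi$, and
\[
B=-\frac{M(\infty)}{2\pi},\qquad E=\|\Phi^{1/2}\eps\|,\qquad D=\Big\|\frac{M+bM_0}y\Big\|,\qquad F=\frac{E^2+D^2}{\mu^2}.
\]
The decomposition \eqref{eq:tree} gives
\begin{equation}\label{eq:epsbound}
|\eps|\lesssim o(1)+\min(1,\rho y+\rho_-/y),\qquad\rho+\rho_-\lesssim E=o(1).
\end{equation}
Differentiating the orthogonality condition gives $\la q,Z\ra=O(|b|E)$, and hence $|b|\lesssim k$.

\begin{lem}\label{lem:mom}
There are functions $P=B/\mu+O(k\sqrt F)$ and $J=O(k\sqrt F)$ such that
\begin{align}
P'&=-x^2-\mu^{-2}\Big(\frac{D^2}{2\pi}+\kappa\rho_-^2-\kappa\varsigma\rho^2\Big)+o(F)+O\Big(x^2E+\frac a{t^2}\Big),\label{eq:P}\\
J'&\ge F-C\mu^{-2}\big(D^2+(b-B)^2+\rho^2+\rho_-^2+b^4\big)-C\frac a{t^2}.\label{eq:J}
\end{align}
\end{lem}

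\begin{proof}
Let $\Psi=(2+\Lambda)\Phi=2(1+\cos Q)\Phi$ and $\hat a=a\mu^2/t^2$. The equation for $p$ gives
\begin{equation}\label{eq:M}
(\partial_s-b-b\Lambda)M=\Phi^2\Lambda(\eps/\Phi)-S,\qquad S=S_1+bS_2,
\end{equation}
where
\[
S_1=\int_0^yN\Phi=O(E^2+\hat a),\qquad S_2=\int_0^yy^2p\Psi=2(1+\cos Q)M+\int_0^y\Phi^2M .
\]
Consequently, for a linear operator $T$,
\begin{equation}\label{eq:mult}
\mu^2\Big(\frac1\mu\int M\,T\eps\Big)'=\int\Phi^2\Lambda(\eps/\Phi)\,T\eps+\int M\,Tq-\int S\,T\eps+b\int M\,[T,\Lambda]\eps .
\end{equation}
All boundary terms below vanish, because $\eps$ is bounded, $|M|\lesssim ky^3$ and $|M-M(\infty)|\lesssim k/y$.

\medskip
\emph{(1): Proof of \eqref{eq:P}.}
Define $-2\pi\mu P=M(\infty)+\int M\Phi\eps$. For $T=\Phi$, the first two terms on the right of \eqref{eq:mult} are
\[
-2\int\eps^2\Phi\Lambda\Phi\qquad\text{and}\qquad\|M/y\|^2+bS_2(\infty).
\]
The last two are $O\big(E(E^2+\hat a+b^2+|b|D)\big)$. Also $\mu^2(M(\infty)/\mu)'=-S_1(\infty)-bS_2(\infty)$. Write $N=-2\eps^2\Lambda\Phi+N_3+N_0$, so that $|N_3|\lesssim|\eps|^3$. The terms quadratic in $\eps$ cancel, and
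\[
2\pi\mu^2P'=-\|M/y\|^2+\int N_3\Phi+o(E^2+D^2)+O(b^2E+\hat a).
\]
Since $\Lambda(Q/y^2)=-M_0/y^2$, we have $\|M_0/y\|^2=\la\Phi,Z\ra$ and $\int y^{-2}M_0(M+bM_0)=\la q,Z\ra$. Hence
\[
\|M/y\|^2=2\pi b^2+D^2+O(b^2E).
\]
In $\int N_3\Phi$, the region $\rho_-/\delta\le y\le\delta/\rho$ contributes $O(\delta+o(1))E^2$ by \eqref{eq:epsbound}. In the two remaining regions we rescale to the neighbouring bubbles and use dominated convergence, together with
\[
\int y^{-2}(4Q-f(Q))=-\big[y^{-2}(\Lambda Q+2Q)\big]_0^\infty=8,\qquad\pi-Q(y)=Q(1/y).
\]
Letting $\delta\to0$, we find
\begin{equation}\label{eq:cubic}
\int N_3\Phi=32(\varsigma\rho^2-\rho_-^2)+o(E^2).
\end{equation}
As $32=2\pi\kappa$, this proves \eqref{eq:P}.

\medskip
\emph{(2): Proof of \eqref{eq:J}.}
For a function $g$ of $y$ write $\wt g=g-g(\infty)M_0/2\pi$. Then $\wt M=M+BM_0$ satisfies \eqref{eq:M} and \eqref{eq:mult} with $S$ replaced by $\wt S+bBy^2\Phi^2$. Moreover $\|\wt M/y\|\lesssim D+|b-B|$, and $\|\Phi^{-1/2}\wt M\|\lesssim k$ by Hardy's inequality. We take $T=T_\infty+4T_0+C_1T_c$, where
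\begin{gather*}
T_\infty\eps=(1-\chi)y^2\Phi\eps,\qquad T_0\eps=\frac\chi{\Phi^2}\Big(2\int_0^yy^2\Phi\eps-y^2\Phi\eps\Big),\\
T_c\eps=-\frac1{\Phi^2}\int_0^y(\eps-\alpha\Phi)\Phi^3,\qquad\alpha=\alpha(\eps)=\frac{\int\eps\Phi^3}{\int\Phi^4}.
\end{gather*}
The integral in $T_c$ may also be taken from infinity. Hardy's inequality gives
\[
\|\Phi^{1/2}T\eps\|+\|y[T,\Lambda]\eps\|\lesssim E,
\]
and $T\eps$ obeys the pointwise bound in \eqref{eq:epsbound}. So $J=4\mu^{-1}\int\wt M\,T\eps$ is $O(k\sqrt F)$. We estimate the four terms of \eqref{eq:mult}.

\smallskip
\noindent$\bullet$ \emph{The first term.}
Integrate by parts. Up to terms containing $\Lambda\chi$, which are $O(\|\Phi\eps\|^2)$, the operators $T_\infty$, $T_0$ and $T_c$ contribute
\[
-\int(1-\chi)y^2\Phi^2(1+4\cos Q)\eps^2,\qquad\int\chi y^2(2\cos Q-1)\eps^2,\qquad\|\Phi(\eps-\alpha\Phi)\|^2 .
\]
The first two weights are $12(1-\chi)\Phi+O(\Phi^2)$ and $\frac14\chi\Phi+O(\Phi^2)$. The total is therefore at least $E^2-C\|\Phi\eps\|^2+C_1\|\Phi(\eps-\alpha\Phi)\|^2$. By orthogonality, $2\pi\alpha=-\int(\eps-\alpha\Phi)\Phi Q$. Splitting this integral at $y=R^{\pm1}$ gives
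\[
\|\Phi\eps\|\le C_R\|\Phi(\eps-\alpha\Phi)\|+CE/R .
\]
Choosing $R$ and then $C_1$ large, we see that the first term is at least $E^2/2$.

\smallskip
\noindent$\bullet$ \emph{The second term.}
Write $q=q_1+(b-B)\Phi$ with $q_1=\Lambda\wt M/(y^2\Phi)$. We have $\|yT\Phi\|<\infty$, and
\[
\int\wt M\,T_\infty q_1=\frac12\int\wt M^2\Lambda\chi,\qquad
\int\wt M\,T_0q_1=\int\frac{2\chi(1-\cos Q)+\frac12\Lambda\chi}{\Phi^2}\,\wt M^2 .
\]
Both weights are bounded and supported in $y\le2$. An integration by parts and Hardy's inequality give $\|yT_cq_1\|\lesssim\|\wt M/y\|$. So the second term is $O(D^2+(b-B)^2)$.

\smallskip
\noindent$\bullet$ \emph{The last two terms.}
We have $\|\Phi^{-1/2}(\wt S_2+By^2\Phi^2)\|\lesssim\|M/y\|+|B|$. Hence all terms carrying a factor $b$ are $O\big(|b|E(|b|+D+|b-B|)\big)$. Finally $|\wt S_1|\lesssim\min(E^2+\hat a,\Phi)$. Splitting at $y=(\delta/E)^{\pm1}$ and using \eqref{eq:epsbound} in the two tails, we get
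\[
\int|\wt S_1\,T\eps|\lesssim\delta(E^2+\hat a)+o(1)\delta^{-2}E^2+\delta^{-1}(\rho+\rho_-)E .
\]
For small fixed $\delta$, Young's inequality now gives \eqref{eq:J}.
\end{proof}

The difference between $x$ and $B/\mu$ is small only on average. For $R=R(t)>0$ let $\chi_R=\chi(r/R)$ and $I_R=\frac1{2\pi}\la\eps,\chi_R\Phi\ra$. Then $|I_R|\lesssim R\sqrt F$. Since $2\pi(b-B)=\la q,\Phi\ra$, differentiation gives
\begin{equation}\label{eq:weak}
x-\frac B\mu=I_R'+O(|x|E)+\frac{R'}{2\pi R}\la\eps,\Phi\Lambda\chi_R\ra+\frac{\la q,(1-\chi_R)\Phi\ra}{2\pi\mu}.
\end{equation}
The last term is $O(k/R)$.

\begin{lem}\label{lem:apriori}
For a small fixed $\delta>0$, the function $Y=P-\delta J$ satisfies $|Y|\lesssim\nu^{-1}$ and $Y'\le C\nu^{-2}$. Moreover
\[
\int_{|t'-t|\le\nu(t)/2}(x^2+F)\,dt'\lesssim\frac1{\nu(t)} .
\]
\end{lem}

\begin{proof}
Lemma \ref{lem:mom} gives, for small $t$ and with $C$ independent of $\delta$,
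\begin{equation}\label{eq:ricc}
Y'\le-\tfrac12(x^2+\delta F)+C\delta Y^2+C\nu^{-2}.
\end{equation}
It therefore suffices to bound $|Y|$. Suppose that $Y(t_1)=-A$ with $A\nu(t_1)$ large and $t_1$ small. We claim that $Y$ reaches $-2A$ on $\mathcal I=[t_1,t_1+100/A]$.

If not, then \eqref{eq:ricc} with $\delta$ small gives $-2A<Y\le-A/2$ on $\mathcal I$, and $\int_{\mathcal I}(x^2+\delta F)\,dt\le4A$. In particular $\int_{\mathcal I}|x|\,dt\le20$. Let $0\le\phi\le1$ be a bump function adapted to $\mathcal I$ with $\int\phi\,dt\ge90/A$. Then $|\int\phi(x-Y)\,dt|\ge25$. On the other hand, \eqref{eq:weak} with the constant $R=\theta/A$ bounds this integral by $C\theta\delta^{-1/2}+o(1)/\theta$. For small $\theta$ this is a contradiction.

Iterating the claim, we find that $Y$ is unbounded on $[t_1,t_1+200/A]$, which is absurd. Large positive values are excluded in the same way, going backwards in time.
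\end{proof}

\section{The inner scales}\label{sec:inner}

Let $j<n$, and take any sequence $t_i\to0$. Translate and rescale so that $t_i$ becomes $0$ and $\nu(t_i)$ becomes $1$. Then $\nu\to1$ locally uniformly. By Lemma \ref{lem:apriori}, $x^2+F$ is bounded in $L^1_{\rm loc}(\R)$, and $\mu\sim\mu_0:=\mu(0)\to0$ on bounded intervals.

By Lemma \ref{lem:apriori} and Helly's theorem, a subsequence of $Y$ converges in $L^2_{\rm loc}$ to a bounded function $Y_\infty$ on $\R$. So do $P$ and $B/\mu$. By \eqref{eq:weak} with small constant $R$, also $x\rightharpoonup Y_\infty$ weakly in $L^2_{\rm loc}$. Passing to the limit in \eqref{eq:P} yields
\begin{equation}\label{eq:limit}
Y_\infty'+Y_\infty^2\le\kappa\varsigma\qquad\text{in }\mathcal D'(\R).
\end{equation}
Mollification preserves this inequality. As $Y_\infty$ is bounded on the whole line, we must have $\varsigma=1$ and $|Y_\infty|\le\sqrt\kappa$. Thus the signs alternate, and in the original variables
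\[
\big|\log\mu(t+\nu(t))-\log\mu(t)\big|\le\sqrt\kappa+o(1).
\]
Summing over successive steps gives \eqref{eq:necC}.

To obtain \eqref{B}, we show that strict inequality in \eqref{eq:limit} costs energy. The functions $G$ and $H$ are translated and rescaled with the solution, which preserves their $L^2$ norms.

\begin{lem}\label{lem:cost}
If $\int_{-4}^4(G^2+H^2)\,dt\le\theta_i^2\mu_0$ with $\theta_i\to0$, then $Y_\infty'+Y_\infty^2=\kappa$ on $(-1,1)$.
\end{lem}

\begin{proof}
\emph{(1): Control of $u_t$ between the two bubbles.}
For a large fixed $N_1$, define $\omega$ by
\[
\omega^{1/N_1}=\big(r^{3/4}\big)^{1/N_1}+\big(\theta_i\mu_0^{1/4}r^{1/4}\big)^{1/N_1}+\big(\mu_0^{3/2}/r\big)^{1/N_1}.
\]
Lemma \ref{lem:carl} applies to this weight, uniformly in $i$. Fix $R_0$ large and $r_0$ small, so that $|f'(u)-4|$ is small for $R_0\mu_0\le r\le r_0$ and $|t|\le3$. For $2\le L\le3$ put
\[
\|g\|_L^2=\int_{R_0\mu_0}^{r_0}\int_{-L}^L\frac{g^2}{\omega^2}\,dt\,\frac{dr}r,\qquad X(L)=\|\sqrt r\,u_t\|_L<\infty .
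\]
We claim that $X(2)\lesssim1$. Let $\zeta=\sqrt r\,u_t-G(t+r)-H(t-r)$. By hypothesis $\|G(t+r)\|_3+\|H(t-r)\|_3\lesssim1$. Differentiating the equation in $t$ gives
\begin{equation}\label{eq:zeta}
r^2(\zeta_{rr}-\zeta_{tt})-\tfrac{15}4\zeta=(f'(u)-4)\zeta+\big(f'(u)-\tfrac14\big)(G+H).
\end{equation}

By \eqref{eq:null}, $2\zeta(t,r)$ is the difference of the integrals of $r'^{-3/2}(f(w)-\frac14w)\,dr'$ over the two characteristics running outwards from $(t,r)$. Here $w$ is the original solution. When we differentiate, the terms from the endpoint $r'=r$ cancel, and those from the far endpoints are bounded. By the energy bound, the part $r'\ge d$ contributes $O(d^{-2})$ to $\nabla\zeta$ in $L^2_t$, for $d\le1$. Hence, for $L<L'\le3$ and $d=L'-L$,
\begin{equation}\label{eq:transport}
\|\nabla\zeta(\cdot,r)\|_{L^2(-L,L)}\lesssim\int_r^{r_0}\|\sqrt{r'}u_t(\cdot,r')\|_{L^2(-L',L')}\frac{dr'}{r'^2}+d^{-2}.
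\end{equation}
Since $r\omega(r')/(r'\omega(r))\le(r/r')^{1/4}$ for $r\le r'$, Schur's test gives
\begin{equation}\label{eq:grad}
\|r\nabla\zeta\|_L\lesssim X(L')+d^{-2}.
\end{equation}

Next consider $r\le R\mu_0$ with $R$ fixed. There $u_t=-x\Phi+\partial_t\eps$, and $x$ and $\eps/\mu_0$ are bounded in $L^2(dt\,dr/r)$. So smooth averages of $u_t$ over time intervals of length $\delta\mu_0$ are bounded in this space by $C_{R,\delta}$. Apply Poincar\'e's inequality to $\zeta$ on these intervals. With \eqref{eq:grad}, it shows that for every $\delta>0$,
\begin{equation}\label{eq:near}
\|\mathbf 1_{r\le R\mu_0}\sqrt r\,u_t\|_L\le\delta X(L')+C_{R,\delta}\,d^{-2}.
\end{equation}
Split \eqref{eq:transport} at $r'=R\mu_0$ with $R$ large, and use \eqref{eq:near} on an intermediate time interval. This shows that $\|\mathbf 1_{r\le2R_0\mu_0}r\nabla\zeta\|_L$ obeys a bound of the same form.

Now apply Lemma \ref{lem:carl} to $\zeta$, multiplied by cutoffs to $R_0\mu_0\le r\le r_0$ and to $|t|\le L+d/2$. The terms on the right are treated as follows.
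\begin{itemize}
\item The right side of \eqref{eq:zeta} contributes a small multiple of $X(L')$, plus $O(1)$.
\item The inner cutoff region is controlled by the two bounds just proved.
\item For $r\le\delta d$, the time cutoff contributes $O(\delta)X(L')+O(d^{-2})$ by \eqref{eq:grad}.
\item For $r\ge\delta d$, and in the outer cutoff region, the energy bounds the cutoff terms by $C_\delta d^{-C}$.
\end{itemize}
Altogether $X(L)\le\frac12X(L')+C(L'-L)^{-C}$. Iterating with gaps that decrease geometrically, with ratio close to $1$, gives $X(2)\lesssim1$. In other words, for $R_0\mu_0\le r\le r_0$,
\begin{equation}\label{eq:ut}
\|u_t(\cdot,r)\|_{L^2(-2,2)}\le c(r)\Big(r^{1/4}+\theta_i\Big(\frac{\mu_0}r\Big)^{1/4}+\Big(\frac{\mu_0}r\Big)^{3/2}\Big),\qquad\int c^2\frac{dr}r\lesssim1 .
\end{equation}

\medskip
\emph{(2): Smallness at $y\sim R$.}
Let $R\gg R_0$. We call a quantity \emph{small} if its upper limit as $i\to\infty$ tends to $0$ as $R\to\infty$. By \eqref{eq:ut}, and by $k\to0$ for $r$ bounded below,
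\begin{equation}\label{eq:small1}
\int_{R\mu}^\infty|u_t|\frac{dr}r\quad\text{is small in }L^2(-2,2).
\end{equation}
We also claim that
\begin{equation}\label{eq:small2}
\mu^{-2}\int_R^{2R}\big(\eps^2+(\Lambda\eps)^2+y^2p^2\big)\quad\text{is small in }L^1(-1,1).
\end{equation}
Let $\Theta=(1-\chi(\frac r{R_0\mu_0}))(\frac r{R\mu_0}+\frac{R\mu_0}r)^{-3/2}$. Multiply
\[
\Lambda^2\eps-\big(f(Q+\eps)-f(Q)\big)=r^2u_{tt}+N_0
\]
by $\chi(|t|)^2\Theta^2\eps$ and integrate against $dt\,dr/r$. For $2R_0\mu_0\le r\le r_0$ we have $|\Lambda\Theta|\le\frac32\Theta$ and $\eps(f(Q+\eps)-f(Q))\ge3\eps^2$. So the left side controls $\Theta^2(\eps^2+(\Lambda\eps)^2)$ there. The inner cutoff costs $O(R^{-3}\mu_0^2)$, and the region $r\ge r_0$ costs $O(R^3\mu_0^3)$. After an integration by parts in $t$, the rest of the right side is bounded by
\[
\int_{-2}^2\int_0^{r_0}\Theta^2r^2\big(u_t^2+x^2\Phi^2+\eps^2\big)\frac{dr}r\,dt\lesssim\mu_0^2\big(R^{-1}+o(1)\big),
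\]
where we used \eqref{eq:ut} and Lemma \ref{lem:apriori}. This proves \eqref{eq:small2}.

\medskip
\emph{(3): The virial identity.}
Write $\chi$ for $\chi(y/R)$, and let
\[
V=\mu^{-1}\la p,\chi\Lambda u\ra,\qquad W=\mu^{-1}\la p,(1-\chi)\Phi\ra,\qquad\Pi=\mu^{-2}\la\chi p,p\ra .
\]
Direct computation gives
\begin{align*}
\mu^2(V'+2xV+\Pi)&=-\frac12\int\Lambda\chi\,\big(y^2p^2+(\Lambda u)^2-4\sin^2u\big)-b\la p,\Lambda\chi\,\Lambda u\ra,\\
\mu^2W'&=\int\Lambda\chi\,\Phi^2\Lambda(\eps/\Phi)-\int(1-\chi)N\Phi+b\la p,\Phi\Lambda\chi-(1-\chi)\Psi\ra .
\end{align*}
Here $(\Lambda u)^2-4\sin^2u=2\Phi^2\Lambda(\eps/\Phi)+O(\eps^2+(\Lambda\eps)^2)$, so the terms linear in $\eps$ cancel in the sum. As for \eqref{eq:cubic}, $\mu^{-2}\int(1-\chi)N\Phi-2\pi\kappa$ is small in $L^1$. By \eqref{eq:small1} and \eqref{eq:small2},
\[
(V+W)'+2xV+\Pi+2\pi\kappa\quad\text{is small in }L^1(-1,1).
\]
Furthermore $W$ is small in $L^2$ by \eqref{eq:small1}, and
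\[
V+W=-2\pi B/\mu+o(\sqrt\Pi),\qquad(2\pi B/\mu+W)^2\le2\pi\Pi .
\]
Test against $\phi^2$ with $\phi\in C_c^\infty(-1,1)$. The terms $o(\sqrt\Pi)$ are absorbed by $o(1)\phi^2\Pi$. Since $B/\mu\to Y_\infty$ strongly and $x\rightharpoonup Y_\infty$, letting $i\to\infty$ and then $R\to\infty$ gives
\[
-2\pi Y_\infty'-4\pi Y_\infty^2+2\pi Y_\infty^2+2\pi\kappa\le0 .
\]
This is the reverse of \eqref{eq:limit}.
\end{proof}

In the situation of the lemma, $\mu/\mu_0$ converges on $[-1,1]$ to a solution of $m''=\kappa m$. Hence $(\mu(1)+\mu(-1))/\mu_0\to2\cosh\sqrt\kappa>6$. Arguing by contradiction, we conclude that in the original variables, for all small $t$ and with $\nu=\nu(t)$,
\[
\mu(t)\le\frac{\mu(t+\nu)+\mu(t-\nu)}6+C\nu\int_{t-4\nu}^{t+4\nu}(G^2+H^2)\,dt'.
\]
Divide by $\nu^2$, integrate over $[t_1,t_2]$ with $t_2$ small, and use $\nu'=o(1)$. This gives
\[
\int_{t_1}^{t_2}\frac\mu{\nu^2}\,dt\le\frac12\int_{t_1}^{t_2}\frac\mu{\nu^2}\,dt+C\Big(\rho(t_1)+\rho(t_2)+\int_0^{2t_2}(G^2+H^2)\,dt\Big).
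\]
Letting $t_1\to0$ proves \eqref{B}.

\section{The outermost scale}

Now $j=n$ and $\nu=t$. By Lemma \ref{lem:apriori}, $\mu$ varies by a bounded factor on dyadic intervals. Call a function $g\ge0$ \emph{tame} if its integrals against $dt/t$ over dyadic intervals are square summable. Each $a_\delta$ is tame by Lemma \ref{lem:flux}.

\begin{lem}\label{lem:tame}
The functions $\mu^2/t^2$ and $k^2$ are tame. In particular $\int_0\mu^4t^{-5}dt<\infty$.
\end{lem}

\begin{proof}
For $T=2^{-i}$ let
\[
X_i=T^{-3}\int_T^{2T}\int_0^\infty(w^2+r^2|\nabla w|^2)\,r\,dr\,dt,\qquad X_i^*=\sum_{|i'-i|\le3}X_{i'} .
\]
The sequence $X_i$ is bounded, and $X_i\gtrsim\mu(T)^2/T^2$. Below, $g_i$ denotes square summable sequences.

Apply Lemma \ref{lem:carl} with $\omega=r^{-1/2}$ to $\sqrt r\,w$, cut off to $t\sim T$. A cutoff at the axis can be removed, since $w$ is bounded and has finite energy. We have $|f(w)-4w|\lesssim|w|^3$ and $|w|\lesssim\min(1,\mu^2/r^2)+o(1)$. Splitting the terms from the time cutoff at $r=\delta T$, we get
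\[
X_i\lesssim\mu(T)^2/T^2+(\delta^2+o(1))X_i^*+C_\delta g_i .
\]

Next let $0\le\phi\in C_c^\infty(1,2)$, $\phi\not\equiv0$, and put $\Xi=r^2\int_0^\pi\phi\big(\frac{t+r\cos\theta}T\big)\sin^4\theta\,d\theta$. Then $r^2\Box\,\Xi=4\Xi$, and therefore
\[
\iint\big(f(w)-4w+N_0\big)\,\Xi\,\frac{dr}r\,dt=0 .
\]
Let $w_0=\iota_n(Q(r/\mu)-\pi)$. We have $w-w_0\to0$ uniformly outside a region $r=o(\mu)$. So replacing $w$ by $w_0$ in this identity costs $o(T^3X_i^*)$. The function $f(w_0)-4w_0$ has a fixed sign, and it has size one for $r\sim\mu$. Hence
\[
\mu(T)^2/T^2\lesssim o(X_i^*)+g_i .
\]
The two inequalities give $X_i\le\frac1{14}X_i^*+Cg_i$ for large $i$. Since $(X_i)$ is bounded, iteration shows that it is square summable.

Finally, the virial identity reads $\frac d{dt}\int u_tu_r\,r^2dr=-k^2+O(a^2)$, and $|\int u_tu_r\,r^2dr|\le k\|ru_r\|_{L^2(r\,dr)}$. Testing against the square of a cutoff shows that the average of $k^2$ over $[T,2T]$ is $O(X_i^*+g_i)$.
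\end{proof}

We turn to the second part of \eqref{eq:necA}. A dot denotes $t\frac d{dt}$. For a small $\delta$ put
\begin{gather*}
X=tx,\qquad z=tP-1,\qquad I=I_{\delta t},\qquad\mathcal F=t^2F,\\
\mathcal G=(X-1)^2+\frac{t^2}{\mu^2}\Big(\frac{D^2}{2\pi}+\kappa\rho_-^2\Big).
\end{gather*}
Then $I^2\lesssim\delta^2\mathcal F$. By Lemma \ref{lem:apriori}, $z^2$, $\mathcal F$ and $\mathcal G$ have bounded dyadic averages.

Write $\err$ for any function which is bounded, for small $t$, by $C\delta(\mathcal F+\mathcal G)+g$ with $g$ tame and $C$ independent of $\delta$. By Lemma \ref{lem:tame} and $E\le(\mu/t)\sqrt{\mathcal F}$, the quantities $k\sqrt{\mathcal F}$, $(1+X^2)E$ and $X^2b^2$ are of this type. After multiplication by $t$, the last two terms of \eqref{eq:weak} are bounded by $C_\delta(a_\delta+(1+|X|)\mu^2/t^2)$, which is tame. So \eqref{eq:P} and \eqref{eq:weak} become
\[
\dot z=z-2(X-1)-\mathcal G+\err,\qquad X-1=z+\dot I+\err .
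\]
With $z_1=z+2I$, it follows that
\begin{equation}\label{eq:ode}
\dot z_1+z_1=2I-\mathcal G+\err,\qquad t\frac d{dt}\Big(\log\frac\mu t+z+I\Big)=-\mathcal G+\err .
\end{equation}
The first equation gives $z_1(t)=t^{-1}\int_0^t(2I-\mathcal G+\err)\,dt'$. The averages of $\mathcal G$ and $|\err|$ are bounded, so
\[
z_1(t)^2\lesssim\frac1t\int_0^t\big(I^2+\mathcal G+|\err|\big)\,dt'.
\]

Let $t<t_1$ be small times at which $\mathcal F\lesssim1$. Every small dyadic interval contains such a time, and $z$, $I$ and $tJ$ are bounded there. In what follows, integrals are over $[t,t_1]$ against $dt'/t'$. The last estimate gives
\[
\int z^2\lesssim1+\int(\mathcal G+\delta\mathcal F+g).
\]
Multiplying \eqref{eq:J} by $t^2$ and integrating gives
\[
\int\mathcal F\lesssim1+\int(\mathcal G+z^2+\delta\mathcal F+g).
\]
The implicit constants do not depend on $\delta$. For small $\delta$ we conclude that $\int\mathcal F\lesssim1+\int(\mathcal G+g)$, and hence that $\int(-\mathcal G+\err)\le C+C\int g$. The second equation in \eqref{eq:ode} now yields
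\[
\log\frac t{\mu(t)}\le C+C\int_t^{t_1}g(t')\,\frac{dt'}{t'} .
\]
This extends to all small $t$, as $\mu$ varies by a bounded factor on dyadic intervals. Replacing $g$ by its dyadic averages gives \eqref{eq:necA}. Theorem \ref{thm:nec} is proved. \qed

\section{Proof of Theorem \ref{thm:main}}

In a Hardy field every quotient has a limit in $[-\infty,\infty]$. We may therefore apply l'H\^opital's rule in both directions whenever the denominator tends to infinity.

Suppose that the tree exists. Theorem \ref{thm:nec} gives the alternation of signs and \eqref{B}, and \eqref{eq:necC} gives \eqref{C} by l'H\^opital's rule. In the variable $\tau=|\log t|$, the function $\gamma=t\ell_n'/\ell_n-1$ is the derivative of $\log(t/\ell_n)$. It is eventually positive and monotone, and it tends to $0$ by \eqref{eq:necA}. Hence
\[
\gamma(\tau)\lesssim\frac1\tau\Big(C+\int_{\tau_0}^\tau|g|\,d\tau'\Big).
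\]
The right side lies in $L^2(d\tau)$ by Hardy's inequality. With the first part of \eqref{eq:necA}, this is \eqref{A}.

Conversely, assume \eqref{A}--\eqref{C}. The function $\sigma_j$ is eventually monotone and lies in $L^1(dt/t)$, so its dyadic suprema are summable. Let $x=\ell_j'/\ell_j$ and $\nu=\ell_{j+1}$. Then $0\le\nu x\lesssim1$ and $\nu'\to0$. L'H\^opital's rule gives inductively $|x^{(m)}|\lesssim|(\nu^{-m})'|=o(\nu^{-m-1})$ for $m\ge1$. Therefore $|\ell_j^{(m)}|\lesssim\ell_j\nu^{-m}$, and
\[
\lim_{t\to0}\nu^2\ell_j''/\ell_j=\big(\lim_{t\to0}\nu x\big)^2\le\kappa .
\]
Theorem \ref{thm:exist} and the symmetry $u\mapsto-u$ now provide the tree, for both alternating sign patterns. \qed

\end{document}
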